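\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}

\title[The Bestvina--Fujiwara criterion in all degrees]{The Bestvina--Fujiwara criterion in all degrees, and bounded cohomology of surface homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a group acts on a Gromov hyperbolic graph with two independent and inequivalent loxodromic elements. Bestvina and Fujiwara proved that its second bounded cohomology is infinite-dimensional. We prove the same in every degree $n\geq 3$, both for reduced bounded cohomology and for the space of classes of zero seminorm. No discreteness of any kind is assumed. It follows that the identity components of the homeomorphism and diffeomorphism groups of a closed orientable surface of positive genus have infinite-dimensional bounded cohomology in all degrees $n\geq2$. We also obtain a dichotomy for closed groups of tree automorphisms.
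\end{abstract}
\maketitle

\section{Introduction}
We construct bounded cohomology classes of every degree $n\geq3$ from group actions on hyperbolic spaces. In degree two, Bestvina and Fujiwara \cite{BF} found a criterion which asks only for two loxodromic elements that the action can tell apart. It applies to actions which are very far from discrete, and Bowden, Hensel and Webb \cite{BHW} used it to find quasimorphisms on groups of surface diffeomorphisms. No criterion of this generality has been available in higher degrees, where the known methods import classes from a quotient or from a well-embedded subgroup, or integrate against an invariant measure. We show that the hypothesis of Bestvina and Fujiwara is enough in every degree. One step of our construction adapts the coarse weights which Dilsavor and Thompson \cite{DT} used to build Gibbs measures on $\mathrm{CAT}(-1)$ spaces.

Throughout, a group $G$ acts by automorphisms on a connected Gromov hyperbolic graph $(X,d)$, which need not be locally finite. Two loxodromic elements are \emph{independent} if they have no common fixed point at infinity. They are \emph{equivalent} if $G$ can move arbitrarily long pieces of the axis of one uniformly close to the axis of the other, respecting orientations; see \S\ref{s.lox}. We write $H^n_b(G)$ for bounded cohomology with trivial real coefficients, and $EH^n_b(G)$ for the kernel of the map to ordinary cohomology. The classes of zero seminorm form a subspace $N^n_b(G)$, and $\overline H{}^n_b(G)=H^n_b(G)/N^n_b(G)$ is the reduced bounded cohomology.

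\begin{thmx}\label{A}
Suppose that $G$ contains two independent and inequivalent loxodromic elements, and let $n\geq 3$. There is a linear map $\Phi:\ell^\infty(\NN)\to EH^n_b(G)$ such that
\[
\tfrac14\limsup_{j\to\infty}|\xi_j|\leq\|\Phi(\xi)\|\leq C_n\limsup_{j\to\infty}|\xi_j|,
\]
where $C_n$ depends only on $n$, and such that $\Phi(\xi)=0$ implies $\xi_j=O(j^{-2})$. In particular, $\overline H{}^n_b(G)$ and $N^n_b(G)$ both have dimension at least $2^{\aleph_0}$.
\end{thmx}

Our main application concerns the groups $\Diff_0(S)$ and $\Homeo_0(S)$ of smooth diffeomorphisms and of homeomorphisms of a surface $S$ which are isotopic to the identity. We regard them as discrete groups.

\begin{thmx}\label{B}
Let $S$ be a closed orientable surface of genus at least one, and let $\Diff_0(S)\leq G\leq\Homeo_0(S)$. Then the conclusion of Theorem \ref{A} holds for $G$, and $H^n_b(G)$ is infinite-dimensional for every $n\geq2$.
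\end{thmx}

The case $n=2$ is due to \cite{BHW}. As far as we know, it was open whether $H^n_b(\Diff_0(S))$ or $H^n_b(\Homeo_0(S))$ is non-zero for even one $n\geq3$. Our last result concerns trees. Here $H^n_{cb}$ denotes continuous bounded cohomology.

\begin{thmx}\label{C}
\begin{enumerate}
\item The conclusion of Theorem \ref{A} holds for every amalgam $A*_CB$ with $|C\backslash A/C|\geq3$ and $B\neq C$, and for every HNN extension in which both associated subgroups are proper.
\item Let $T$ be a locally finite tree with all valences at least $3$. Let $G\leq\Aut(T)$ be a closed subgroup which fixes no end and preserves no proper subtree. Then either $G$ is $2$-transitive on $\partial T$ and $H^n_{cb}(G)=0$ for all $n\geq1$, or $H^n_{cb}(G)$ is infinite-dimensional for all $n\geq3$.
\end{enumerate}
\end{thmx}

The vanishing in (2) is a theorem of Bucher and Monod \cite{BM}.

\subsection{Previous results}
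In degree two, the counting quasimorphisms of Brooks \cite{Br} were extended to hyperbolic groups by Epstein and Fujiwara \cite{EF}, and to the setting of Theorem \ref{A} in \cite{BF}. For degree two versions of Theorem \ref{C}, see Fujiwara \cite{Fu}, Caprace and Fujiwara \cite{CF}, and Iozzi, Pagliantini and Sisto \cite{IPS}.

In degree three, Soma \cite{So1,So2} used hyperbolic $3$-manifolds to find classes on free groups, including non-zero classes of zero seminorm. Frigerio, Pozzetti and Sisto \cite{FPS} showed that exact classes of any degree $n\geq2$ extend from hyperbolically embedded subgroups. They deduced that $\overline H{}^3_b$ is infinite-dimensional for acylindrically hyperbolic groups, and the same was proved for $N^3_b$ in \cite{FFPS}.

Degrees $n\geq4$ were long inaccessible even for free groups; see \cite{Mo}. The recent preprint \cite{Jo} shows that $H^n_b(F_2)$ is infinite-dimensional for all $n\geq2$, by pulling back volume classes along epimorphisms. Together with \cite{FPS}, this gives the same conclusion for acylindrically hyperbolic groups. Certain big mapping class groups and braided Thompson groups are treated in \cite{Big} by extending classes from free subgroups. For groups of measure-preserving transformations, classes in all degrees were found by Brandenbursky \cite{Bra}.

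The groups $\Diff_0(S)$ and $\Homeo_0(S)$ preserve no probability measure on $S$. They are simple, so they have no useful quotients and are not acylindrically hyperbolic. Our proof builds cocycles directly on $X$, and uses none of the results above in degrees $n\geq3$.

\subsection{Proof ideas and challenges}
In a branching space, the integral of a potential along a segment depends on how the segment is extended. Dilsavor and Thompson \cite{DT} take the supremum over all choices. The resulting weight is invariant, but it is additive only up to a uniform error. This is the roughly geodesic property of Cantrell and Tanaka \cite{CT}. The error is overcome at the end of \cite{DT} by a quantity which diverges along nested partitions. We borrow the supremum, although we need no theorem from \cite{DT}.

\subsubsection{On the construction of the cochains}
Our potentials measure how closely a pair of points resembles a $G$-translate of a long model segment. One cannot sum over translates, since uncountably many of them may be nearly parallel. We instead integrate over the subsegments of a geodesic, and take a supremum over geodesics with the same endpoints. The remaining arguments of the cochain enter through their positions along the subsegment. On a tree this procedure commutes with the coboundary, in the spirit of the aligned cochains of \cite{BM}. On $X$ it does so up to a uniform error (Proposition \ref{rough}).

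\subsubsection{On non-triviality}
We need cocycles on intervals whose absolute values have bounded sum, but whose primitives have a large sum of squares. We build them by induction on the degree, using nested partitions into cylinders and a device modelled on the stepping-up lemma of Ramsey theory \cite{EHR}. The first property gives a uniform bound on our cocycles. The second, together with Bessel's inequality on random geodesics, shows that their primitives are large. The sum of squares plays the role that the Kullback--Leibler divergence plays in \cite{DT}.

\subsection{Organization of paper}
Background is collected in \S\ref{s.prelim}. The cocycles on intervals are built in \S\ref{s.systems}, and \S\ref{s.weight} turns them into cochains on $X$. We estimate these cochains and prove Theorem \ref{A} in \S\ref{s.main}. Theorems \ref{B} and \ref{C} are deduced in \S\ref{s.app}.

\section{Preliminaries}\label{s.prelim}

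\subsection{Bounded cohomology}
For a set $Y$ and a function $\theta:Y^q\to\RR$, let
\[
\delta\theta(y_0,\dots,y_q)=\sum_{i=0}^q(-1)^i\theta(y_0,\dots,\widehat{y_i},\dots,y_q).
\]
We allow $q=0$, in which case $\theta$ is a number and $\delta\theta$ is the constant function with that value. We call $\theta$ a \emph{cocycle} if $\delta\theta=0$. The space $H^n_b(G)$ is the cohomology of the complex of bounded left-invariant functions $G^{n+1}\to\RR$. The seminorm of a class is the infimum of the supremum norms of its representatives. We fix a vertex $o\in X$, and regard $G$-invariant functions on $X^{n+1}$ as functions on $G^{n+1}$ through the map $g\mapsto go$.

\subsection{Facts from coarse geometry}
A reference for this subsection is \cite{CDP}. We write $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$, and fix $\delta_X\geq0$ so that
\begin{equation}\label{four}
d(x,y)+d(z,w)\leq\max\{d(x,z)+d(y,w),\,d(x,w)+d(y,z)\}+2\delta_X
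\end{equation}
for all $x,y,z,w\in X$. Geodesics $\sigma:[0,D]\to X$ have unit speed, and are extended to $\RR$ by constants when convenient. Applying \eqref{four} to $z,\sigma(t),\sigma(0),\sigma(D)$ gives the following.

\begin{lemma}\label{close}
Let $t\in[0,D]$. If $d(\sigma(0),z)\leq t+C$ and $d(z,\sigma(D))\leq D-t+C$, then $d(z,\sigma(t))\leq C+2\delta_X$.
\end{lemma}

\begin{lemma}\label{broken}
If $(o_{i-1}|o_{i+1})_{o_i}\leq C$ and $d(o_{i-1},o_i)>2C+2\delta_X$ for all $i$, then $d(o_0,o_j)\geq\sum_{i=1}^jd(o_{i-1},o_i)-2j(C+\delta_X)$.
\end{lemma}
\begin{proof}
It suffices to show that $(o_0|o_{i+1})_{o_i}\leq C+\delta_X$ for all $i$. If this holds for $i-1$, then $(o_0|o_{i-1})_{o_i}=d(o_{i-1},o_i)-(o_0|o_i)_{o_{i-1}}>C+\delta_X$. By \eqref{four}, $\min\{(o_0|o_{i-1})_{o_i},(o_0|o_{i+1})_{o_i}\}\leq C+\delta_X$, so it holds for $i$.
\end{proof}

\begin{lemma}[Tree approximation, {\cite[Chapter 8]{CDP}}]\label{tree}
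Let $Y$ be a union of geodesics $[x_0,x_1],\dots,[x_0,x_q]$ in $X$. There is a finite metric tree $\mathcal T$ and a surjection $P:Y\to\mathcal T$ which is isometric on each $[x_0,x_i]$, and which changes distances by at most a constant depending only on $q$ and $\delta_X$.
\end{lemma}

\subsection{Inequivalent loxodromic elements}\label{s.lox}
An element $f$ is \emph{loxodromic} if $\|f\|=\lim d(o,f^io)/i$ is positive. We define its \emph{axis} by $A_f(t)=f^{\lfloor t/\|f\|\rfloor}o$ for $t\in\RR$. By stability of quasi-geodesics, $i\mapsto d(o,f^io)$ is additive on $\NN$ up to a bounded error. Hence $d(A_f(t),A_f(t'))-|t-t'|$ is bounded.

We write $f\sim f'$ if there is $K$ such that, for every $R$, there are $g\in G$ and $z,z'\in\RR$ with
\[
d(gA_f(z+t),A_{f'}(z'+t))\leq K\quad\text{for all }t\in[0,R].
\]
This is the equivalence relation of \cite{BF}, written in terms of parametrized axes.

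\begin{proposition}[{\cite[Proposition 2]{BF}}]\label{BFprop}
If $G$ contains two independent and inequivalent loxodromic elements, then there are loxodromic elements $f_1,f_2,\dots$ such that $f_1,f_1^{-1},f_2,f_2^{-1},\dots$ are pairwise inequivalent.
\end{proposition}

\begin{remark}\label{indep}
It is enough to have an independent pair and an inequivalent pair $f,f'$. Indeed, the first pair yields infinitely many pairwise independent loxodromic elements. One of these is independent of both $f$ and $f'$, and it cannot be equivalent to both.
\end{remark}

\section{Systems of cocycles on intervals}\label{s.systems}

Let $[m]=\{1,\dots,m\}$, and let $(S_\alpha)$ be a finite family of non-empty intervals in $[m]$, with repetitions allowed. A \emph{family in $q$ variables} is a collection $\theta=(\theta_\alpha)$ of functions $\theta_\alpha:S_\alpha^q\to\RR$. We define $\delta\theta=(\delta\theta_\alpha)$, computing each coboundary inside $S_\alpha$. In sums over $\alpha$, a function on $S_\alpha^q$ is taken to be zero elsewhere on $[m]^q$. We set
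\[
\|\theta\|_1=\max_{\mathbf t\in[m]^q}\sum_\alpha|\theta_\alpha(\mathbf t)|,\qquad
\|\theta\|_2=\max_{\mathbf t\in[m]^q}\Big(\sum_\alpha\theta_\alpha(\mathbf t)^2\Big)^{1/2}.
\]

\begin{proposition}\label{system}
For every $k\geq0$ and $M>0$, there are $m$, intervals $S_\alpha\subseteq[m]$, and a family $\omega$ of alternating cocycles in $k+1$ variables such that:
\begin{enumerate}
\item $\|\omega\|_1\leq(k+1)!$;
\item every family $\eta$ in $k$ variables with $\|\omega-\delta\eta\|_2\leq\frac12$ has $\|\eta\|_2\geq M$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $k=0$, take $m\geq4M^2$, and let $S_\alpha=\{\alpha\}$ and $\omega_\alpha=1$ for $\alpha\in[m]$. In (2), each $\eta_\alpha$ is a number which is at least $\frac12$, so $\|\eta\|_2\geq\sqrt m/2$.

Suppose that $m$, $(S_\alpha)$ and $\omega$ are given for $k$. The new set of points is $Y=\{-1,0,1\}^{[m]}$, ordered lexicographically with digit $m$ the most significant. The new indices are the pairs $(\alpha,J)$, where $J\subseteq Y$ is a cylinder obtained by prescribing all digits above $\max S_\alpha$. The interval attached to $(\alpha,J)$ is $J$.

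For $x,y\in Y$, let $\kappa_\alpha(x,y)$ be the largest $j\in S_\alpha$ with $x(j)\neq y(j)$, or $\min S_\alpha$ if there is none. Let $F_\alpha(x)=x(\min S_\alpha)$. For each $x$, the function
\[
\omega_\alpha^x(y_0,\dots,y_k)=\omega_\alpha(\kappa_\alpha(x,y_0),\dots,\kappa_\alpha(x,y_k))
\]
is an alternating cocycle on $Y$. On $J^{k+2}$ we define
\[
\Omega_{\alpha,J}(y_0,\dots,y_{k+1})=\sum_{i=0}^{k+1}(-1)^iF_\alpha(y_i)\,\omega_\alpha^{y_i}(y_0,\dots,\widehat{y_i},\dots,y_{k+1}).
\]
This function is alternating. Collecting the terms containing $F_\alpha(y_i)$ gives
\[
\delta\Omega_{\alpha,J}(y_0,\dots,y_{k+2})=-\sum_i(-1)^iF_\alpha(y_i)\,\delta\omega_\alpha^{y_i}(y_0,\dots,\widehat{y_i},\dots,y_{k+2})=0.
\]

We check (1). The value $\Omega_{\alpha,J}(\mathbf y)$ depends only on the restrictions of the $y_i$ to $S_\alpha$. If it is non-zero, these restrictions are therefore distinct. Since all $y_i$ lie in $J$, it follows that for $i\neq l$ the number $\kappa_\alpha(y_i,y_l)$ is the largest $j\in[m]$ with $y_i(j)\neq y_l(j)$. Call this $\kappa_{il}$; it does not depend on $\alpha$. For each $\alpha$, at most one $J$ contains $\mathbf y$. Thus
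\[
\sum_{\alpha,J}|\Omega_{\alpha,J}(\mathbf y)|\leq\sum_{i=0}^{k+1}\sum_\alpha\big|\omega_\alpha((\kappa_{il})_{l\neq i})\big|\leq(k+2)\|\omega\|_1.
\]

We check (2). Let $x$ be uniformly distributed in $\{-1,1\}^{[m]}$. Let $x^j$ be obtained from $x$ by replacing the digits $1,\dots,j$ with $0$, and let $J_\alpha(x)$ be the cylinder for $\alpha$ which contains $x$. For $j\in S_\alpha$ we have
\begin{equation}\label{xj}
x^j\in J_\alpha(x),\qquad\kappa_\alpha(x,x^j)=j,\qquad F_\alpha(x^j)=0.
\end{equation}
Given a family $H=(H_{\alpha,J})$ in $q+1$ variables, define a family in $q$ variables on the intervals $S_\alpha$ by
\[
(RH)_\alpha(j_1,\dots,j_q)=\EE\big[F_\alpha(x)\,H_{\alpha,J_\alpha(x)}(x,x^{j_1},\dots,x^{j_q})\big].
\]
By Jensen's inequality, $\|RH\|_2\leq\|H\|_2$. By \eqref{xj}, $R\Omega=\omega$.

We also have $R\delta H=-\delta RH$. To see this, expand $\delta H_{\alpha,J_\alpha(x)}(x,x^{j_0},\dots,x^{j_q})$. The term omitting $x$ depends only on digits above $\min S_\alpha$, so its product with $F_\alpha(x)$ has mean zero. The other terms give $-\delta RH$.

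Now suppose that $\|\Omega-\delta H\|_2\leq\frac12$, and let $\eta=-RH$. Then $\omega-\delta\eta=R(\Omega-\delta H)$ has norm at most $\frac12$. Hence $\|H\|_2\geq\|\eta\|_2\geq M$.
\end{proof}

\section{The weighted construction}\label{s.weight}

Assume the hypothesis of Theorem \ref{A}, and let $k=n-2\geq1$. Fix $M>0$, and let $m$, $(S_\alpha)$ and $\omega$ be given by Proposition \ref{system}.

The construction depends on a large parameter $L$, and we set $r=L/20$. Until \S\ref{s.assemble}, the constants in $O(\cdot)$ may depend on the action, on the data just fixed, and on the family $\theta$ under discussion. \emph{They never depend on $L$, or on any points or geodesics in $X$.} All statements are made for sufficiently large $L$.

\subsection{Words and potentials}
For each $t\in[m]$ we form a \emph{block} of \emph{slots}. In order, it consists of:
\begin{itemize}
\item an \emph{opening slot} for each $\alpha$ with $\min S_\alpha=t$;
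\item two \emph{central slots};
\item a \emph{closing slot} for each $\alpha$ with $\max S_\alpha=t$.
\end{itemize}
We list the blocks in increasing order, add one extra slot at each end, and number the slots $1,\dots,N$. Each opening or closing slot has two \emph{letters}, with signs $+1$ and $-1$. Every other slot has one letter. Different slots have different letters.

A \emph{word} $u=p_1\cdots p_{|u|}$ is a choice of one letter in each of $|u|\geq4$ consecutive slots, which we number $\nu(u)+1,\dots,\nu(u)+|u|$. It is an \emph{$\alpha$-word} if it runs from the opening slot of $\alpha$ to the closing slot of $\alpha$. In that case, $\chi(u)$ is the product of the signs of its first and last letters. We also define a \emph{label} $\lambda_u(z)\in S_\alpha$ for $z>0$: it is the index of the block containing the slot
\begin{equation}\label{slot}
\nu(u)+\min\{|u|,\lceil z/L\rceil\}.
\end{equation}

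Assign to the letters $p$ distinct elements $f_p$ from Proposition \ref{BFprop}. Let $h_p=f_p^{\lfloor L/\|f_p\|\rfloor}$ and $h_u=h_{p_1}\cdots h_{p_{|u|}}$.

\begin{lemma}\label{model}
Let $u=p_1\cdots p_{|u|}$ be a word, and let $g_i=h_{p_1}\cdots h_{p_i}$, with $g_0=1$. Then $d(g_io,g_jo)=|i-j|L+O(1)$. Every geodesic $\gamma$ from $o$ to $h_uo$ satisfies
\[
d\big(\gamma((i-1)L+t),\,g_{i-1}A_{f_{p_i}}(t)\big)=O(1)\qquad(1\leq i\leq|u|,\ 0\leq t\leq L).
\]
\end{lemma}
\begin{proof}
For any letters $p,p'$, the product $(h_p^{-1}o|h_{p'}o)_o$ is bounded independently of $L$. Otherwise, by Lemma \ref{close}, the axes of $f_p^{-1}$ and $f_{p'}$ would stay uniformly close for arbitrarily long times, and we would have $f_p^{-1}\sim f_{p'}$. The first claim now follows from Lemma \ref{broken}, and the second from Lemma \ref{close}.
\end{proof}

For $x,x'\in X$, we define
\begin{align*}
\Delta_u(x,x')&=\inf_{g\in G}\max\{d(x,go),\,d(x',gh_uo)\},\\
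W_u(x,x')&=\frac{3}{4r^2}\max\Big\{0,\,1-\frac{\Delta_u(x,x')}{r}\Big\}.
\end{align*}
The \emph{potential} $W_u$ is $G$-invariant, and is Lipschitz with constant $O(L^{-3})$. Moreover,
\begin{equation}\label{length}
W_u(x,x')>0\quad\Longrightarrow\quad\big|d(x,x')-|u|L\big|\leq2r+O(1).
\end{equation}

\subsection{Weight function}
Let $\theta$ be a family of alternating functions in $q\geq1$ variables. Let $\sigma:[0,D]\to X$ be a geodesic from $x$ to $x'$, and let $\mathbf y\in X^q$. The \emph{position} of $y_i$ is $\tau_i=(y_i|x')_x\in[0,D]$. We define
\begin{equation}\label{I}
I_\theta(\sigma;\mathbf y)=\sum_{\alpha,u}\chi(u)\int_0^{\min\tau_i}\!\!\int_{\max\tau_i}^{D}W_u(\sigma(s),\sigma(s'))\,\theta_\alpha\big((\lambda_u(\tau_i-s))_{i=1}^q\big)\,ds'\,ds,
\end{equation}
where $u$ ranges over the $\alpha$-words. There may be no equivariant way to choose $\sigma$, so we define the \emph{weight}
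\[
\overline I_\theta(x,x';\mathbf y)=\sup\{I_\theta(\sigma;\mathbf y):\sigma\text{ is a geodesic from }x\text{ to }x'\}.
\]
Finally, we let
\begin{equation}\label{Psi}
\Psi\theta(x_0,\dots,x_{q+1})=\frac1{q!}\sum_\pi\sgn(\pi)\,\overline I_\theta(x_{\pi(0)},x_{\pi(1)};x_{\pi(2)},\dots,x_{\pi(q+1)}),
\end{equation}
where $\pi$ ranges over the permutations of $\{0,\dots,q+1\}$.

The integrands in \eqref{I} are $O(L^{-2})$. By \eqref{length}, they vanish outside a square of side $O(L)$ centered at $(\tau_1,\tau_1)$. Thus $\Psi\theta$ is bounded. It is also alternating and $G$-invariant, and by \eqref{length} it vanishes on tuples of diameter at most $L$.

\subsection{The roughly geodesic property in higher degree}

\begin{proposition}\label{rough}
We have $\|\delta\Psi\theta-\Psi\delta\theta\|_\infty=O(L^{-1})$.
\end{proposition}
\begin{proof}
Fix $x_0,\dots,x_{q+2}\in X$. Take $P:Y\to\mathcal T$ from Lemma \ref{tree}, and let $\bar x_i=P(x_i)$. Choose a section $\iota:\mathcal T\to Y$ of $P$ which is isometric on each of finitely many arcs partitioning $\mathcal T$.

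We first prove an exact identity on $\mathcal T$. Add two symbols $\ominus,\oplus$ to $S_\alpha$. Let $\widetilde\theta_\alpha$ be the alternating function in $q+2$ variables on the enlarged set which vanishes unless both symbols occur, and which satisfies $\widetilde\theta_\alpha(\ominus,\oplus,\mathbf t)=\theta_\alpha(\mathbf t)$ for $\mathbf t\in S_\alpha^q$. Faces which omit one of the two symbols contribute nothing to its coboundary, so
\begin{equation}\label{tilde}
\delta\widetilde\theta_\alpha=\widetilde{\delta\theta_\alpha}.
\end{equation}
Let $u$ be an $\alpha$-word and let $z\neq z'$ in $\mathcal T$. For $y\in\mathcal T$ with projection $y'$ to $[z,z']$, set $\Lambda^u_{z,z'}(y)=\ominus$ if $y'=z$, set $\Lambda^u_{z,z'}(y)=\oplus$ if $y'=z'$, and set $\Lambda^u_{z,z'}(y)=\lambda_u(d(z,y'))$ otherwise. Using length measure on $\mathcal T$, define
\[
\Psi^{\mathcal T}\theta(y_0,\dots,y_{q+1})=\sum_{\alpha,u}\chi(u)\iint_{\mathcal T\times\mathcal T}W_u(\iota z,\iota z')\,\widetilde\theta_\alpha\big((\Lambda^u_{z,z'}(y_i))_i\big)\,dz\,dz'.
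\]
By \eqref{tilde}, $\delta\Psi^{\mathcal T}\theta=\Psi^{\mathcal T}\delta\theta$.

It remains to show that $\Psi$ and $\Psi^{\mathcal T}$ differ by $O(L^{-1})$ on corresponding subtuples of $(x_i)$ and $(\bar x_i)$, both for $\theta$ and for $\delta\theta$. The two cases are the same, and we treat $\theta$.

A pair $(z,z')$ contributes only if one point $\bar x_a$ projects to $z$, another point $\bar x_b$ projects to $z'$, and the rest project to the interior of $[z,z']$. Let $\bar\sigma:[0,\bar D]\to\mathcal T$ be the geodesic from $\bar x_a$ to $\bar x_b$, and let $\bar\tau_i$ be the positions of the other points along it. The condition says that $(z,z')=(\bar\sigma(s),\bar\sigma(s'))$ with $s<\min\bar\tau_i$ and $s'>\max\bar\tau_i$. Therefore $\Psi^{\mathcal T}\theta$ is given by \eqref{Psi}, with each weight replaced by the expression \eqref{I} for $\iota\circ\bar\sigma$, $\bar D$ and $\bar\tau_i$.

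Let $\sigma:[0,D]\to X$ be any geodesic from $x_a$ to $x_b$. We have $\bar D=D+O(1)$ and $\bar\tau_i=\tau_i+O(1)$. Lemma \ref{close} gives $d(\iota\bar\sigma(s),\sigma(s))=O(1)$. Both versions of the integrand in \eqref{I} are $O(L^{-2})$, and are supported in a square of side $O(L)$. Their domains and labels agree unless $s$ or $s'$ is within $O(1)$ of $0$, of $D$, or of some $\tau_i-jL$ with $0\leq j\leq N$. This exceptional part of the square has area $O(L)$. Elsewhere the integrands differ by $O(L^{-3})$. So the integrals differ by $O(L^{-1})$. The estimate is uniform in $\sigma$, and hence passes to the supremum.
\end{proof}

\section{Bounded cocycles with large primitives}\label{s.main}

\subsection{Reading words along a geodesic}
Fix a geodesic $\sigma:[0,D]\to X$. An interval $J\subseteq[0,D]$ has \emph{color} $f$ if there are $g\in G$ and $z\in\RR$ with $d(\sigma(t),gA_f(z+t))=O(1)$ for $t\in J$. Our colors are the finitely many elements $f_p^{\pm1}$, which are pairwise inequivalent. By the definition of $\sim$,
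\begin{equation}\label{colors}
\text{intervals of different colors overlap in length }O(1).
\end{equation}

An \emph{occurrence} of a word $u$ is a triple $(s,s',g)$ with $0\leq s<s'\leq D$, such that $d(\sigma(s),go)<r$ and $d(\sigma(s'),gh_uo)<r$.

\begin{lemma}\label{offset}
To each occurrence of $u=p_1\cdots p_{|u|}$ one can attach a number $a$ with
\[
|s-a|\leq d(\sigma(s),go)+O(1),\qquad\big|s'-a-|u|L\big|\leq d(\sigma(s'),gh_uo)+O(1),
\]
such that the part of $[a+(i-1)L,a+iL]$ inside $[a+2r,a+|u|L-2r]$ has color $f_{p_i}$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a geodesic from $go$ to $gh_uo$. Together with $\sigma|_{[s,s']}$, it bounds a quadrilateral whose other sides are shorter than $r$. For $z\in[2r,|u|L-2r]$, the point $\gamma(z)$ is at distance at least $r-O(1)$ from the short sides. Since quadrilaterals are uniformly slim, $\gamma(z)$ is within $O(1)$ of $\sigma(z^*)$ for some $z^*\in[s,s']$. The triangle inequality gives
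\begin{align*}
|z^*-s-z|&\leq d(\sigma(s),go)+O(1),\\
\big|s'-z^*-(|u|L-z)\big|&\leq d(\sigma(s'),gh_uo)+O(1).
\end{align*}
The map $z\mapsto z^*$ preserves distances up to $O(1)$. By the first inequality, it preserves the order of the two endpoints. Hence $z^*=a+z+O(1)$ for some $a$. The estimates follow, and the colors are given by Lemma \ref{model}.
\end{proof}

We call $[a+2r,a+|u|L-2r]$ the \emph{core} of the occurrence, and $a-\nu(u)L$ its \emph{origin}. The core contains $[s+4r,s'-4r]$ and is contained in $[s,s']$.

\begin{lemma}\label{align}
Suppose that occurrences of $u$ and $u'$ have cores which overlap in length at least $3L/2$. Then their origins differ by $O(1)$, and $u$ and $u'$ have the same letter in every slot which they share.
\end{lemma}
\begin{proof}
Write $p_i,p'_i$ for the letters, and $a,a'$ for the numbers from Lemma \ref{offset}. The overlap contains $[z-L/4,z+L/4]$ for some $z=a+iL$. The two halves of this interval have the different colors $f_{p_i}$ and $f_{p_{i+1}}$. By \eqref{colors}, a colored interval of $u'$ cannot extend more than $O(1)$ to both sides of $z$. Thus $z=a'+i'L+O(1)$ for some $i'$.

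Applying \eqref{colors} to the left of $z$ gives $p_i=p'_{i'}$. A letter determines its slot, so $\nu(u)+i=\nu(u')+i'$, and the origins differ by $O(1)$. It follows that the two colored intervals belonging to any shared slot overlap in length at least $L/2$. By \eqref{colors}, the letters agree.
\end{proof}

\subsection{The upper bound}
The constant in the next result does not depend on $M$. Let $E_k=8\cdot3^{k+1}(k+1)!$.

\begin{proposition}\label{upper}
For all $\sigma$ and $\mathbf y\in X^{k+1}$, we have $|I_\omega(\sigma;\mathbf y)|\leq E_k$. Moreover, $I_\omega(\sigma;\mathbf y)=O(L^{-1/2})$ unless $\max\tau_i-\min\tau_i\in[L^{1/2},L^2]$.
\end{proposition}
\begin{proof}
Consider the triples $(u,s,s')$ in \eqref{I} with $W_u(\sigma(s),\sigma(s'))>0$, and choose an occurrence $(s,s',g)$ of $u$ for each. We have $s<\tau_1<s'$ and $s'-s\geq4L-4r$. Divide the triples into two classes, according to whether $\tau_1-s\geq2L-2r$ or not. In the first class every core contains $[\tau_1-2L+6r,\tau_1-4r]$. In the second every core contains $[\tau_1+4r,\tau_1+2L-6r]$. Both intervals have length $3L/2$.

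Fix a class. By Lemma \ref{align}, all of its origins are within $O(1)$ of one number $e$, and it involves at most one $\alpha$-word $u$ for each $\alpha$. By Lemma \ref{offset},
\[
|s-e-\nu(u)L|\leq r+O(1),\qquad\big|s'-e-(\nu(u)+|u|)L\big|\leq r+O(1).
\]
So for each $\alpha$, the integral of the potential over the class is at most
\[
\frac3{4r^2}(2r+O(1))^2\leq4.
\]
The slot \eqref{slot} which defines $\lambda_u(\tau_i-s)$ differs from $(\tau_i-e)/L$ by less than $3/2$. Hence the tuple of labels lies in a set of at most $3^{k+1}$ tuples, and this set does not depend on $\alpha$. The class thus contributes at most $4\cdot3^{k+1}\|\omega\|_1$ in absolute value. This proves the first claim.

Let $w=\max\tau_i-\min\tau_i$. If $w>L^2$, then $I_\omega=0$ by \eqref{length}. Since $k\geq1$ and $\omega_\alpha$ is alternating, the integrand vanishes when $\lambda_u(\tau_1-s)=\lambda_u(\tau_2-s)$. This equality holds for $s$ outside a set of measure at most $Nw$. Hence $I_\omega=O(w/L)$, which handles $w<L^{1/2}$.
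\end{proof}

\subsection{The lower bound}
Choose a letter in each of the $N$ slots, uniformly and independently, to obtain a random word $v$. Let $v_\alpha$ be the $\alpha$-word contained in $v$, and let $\chi_\alpha=\chi(v_\alpha)$. Different indices have different opening and closing slots, so the random variables $\chi_\alpha$ are orthonormal.

Let $g_-=1$ and $g_+=h_v$. For $t\in[m]$, let $g_t$ be the product of the elements $h_p$ along $v$, up to and including the first central slot of block $t$. For $\mathbf t=(t_1,\dots,t_q)\in[m]^q$, write
\[
\mathbf g(\mathbf t)=(g_-,g_+,g_{t_1},\dots,g_{t_q}).
\]
The finitely many possible values of $\mathbf g(\mathbf t)$ with $q=k+1$ are called \emph{test tuples}.

\begin{lemma}\label{test}
For $\mathbf t\in[m]^{k+1}$, we have $\Psi\omega(\mathbf g(\mathbf t))=\sum_\alpha\chi_\alpha\omega_\alpha(\mathbf t)+O(L^{-1})$.
\end{lemma}
\begin{proof}
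We sort the terms of \eqref{Psi} by the endpoints of the geodesic $\sigma$.

Suppose that one of $g_\pm o$ is among the arguments $\mathbf y$. By Lemma \ref{model}, its position is within $O(1)$ of $0$ or $D$. The integrands are then supported on a set of area $O(L)$, and the term is $O(L^{-1})$.

Suppose that $\sigma$ runs from $g_+o$ to $g_-o$. By Lemma \ref{model}, its domain is divided into intervals of length $L+O(1)$ with colors of the form $f_p^{-1}$. By \eqref{colors} and Lemma \ref{offset}, no word occurs along $\sigma$. The term is zero.

Finally, suppose that $\sigma$ runs from $g_-o$ to $g_+o$. Then $(0,D,1)$ is an occurrence of $v$ with origin $O(1)$. By Lemma \ref{align}, the only $\alpha$-word which occurs is $u=v_\alpha$, and all of its occurrences have origin $O(1)$. Let
\[
\rho(s,s')=\max\big\{|s-\nu(u)L|,\ |s'-(\nu(u)+|u|)L|\big\}.
\]
Lemma \ref{model} gives $\Delta_u(\sigma(s),\sigma(s'))\leq\rho+O(1)$. If $\Delta_u<r$, then Lemma \ref{offset} gives $\rho\leq\Delta_u+O(1)$. Therefore
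\[
W_u(\sigma(s),\sigma(s'))=\frac3{4r^2}\max\{0,1-\rho/r\}+O(L^{-3}),
\]
and this function is supported where $\rho\leq r+O(1)$. The two extra slots ensure that this square lies in $[0,D]^2$. The integral of $W_u$ over it is $1+O(L^{-1})$.

The position $\tau$ of $g_to$ is $jL+O(1)$, where $j$ and $j+1$ are the central slots of block $t$. So throughout the square, we have $s<\tau<s'$ if and only if $t\in S_\alpha$, and in that case $\lambda_u(\tau-s)=t$. Hence
\[
I_\omega\big(\sigma;(g_{t_i}o)_i\big)=\sum_\alpha\chi_\alpha\omega_\alpha(\mathbf t)+O(L^{-1}).
\]
Since $\omega$ is alternating, each of the $(k+1)!$ terms of this last kind in \eqref{Psi} has this value once its sign is included.
\end{proof}

Let $\beta_\alpha=\omega_\alpha(\min S_\alpha,\,\cdot\,)$. This is an alternating family in $k\geq1$ variables with $\delta\beta=\omega$. We set
\[
b=\Psi\beta.
\]
This is a bounded invariant cochain of degree $n-1$. By Proposition \ref{rough},
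\begin{equation}\label{db}
\|\delta b-\Psi\omega\|_\infty=O(L^{-1}).
\end{equation}

\begin{proposition}\label{lower}
Let $B:G^n\to\RR$ be left-invariant, and suppose that $|\delta b-\delta B|\leq\frac14$ on all test tuples. Then $\|B\|_\infty\geq M$.
\end{proposition}
\begin{proof}
By \eqref{db} and Lemma \ref{test}, for large $L$ the random variable
\[
Z_{\mathbf t}=\sum_\alpha\chi_\alpha\omega_\alpha(\mathbf t)-\delta B(\mathbf g(\mathbf t))
\]
satisfies $|Z_{\mathbf t}|\leq\frac12$ for every $\mathbf t\in[m]^{k+1}$. For $\mathbf s\in S_\alpha^k$, define $\eta_\alpha(\mathbf s)=\EE[\chi_\alpha B(\mathbf g(\mathbf s))]$. Bessel's inequality gives $\|\eta\|_2\leq\|B\|_\infty$.

Let $\mathbf t\in S_\alpha^{k+1}$, and expand $\delta B(\mathbf g(\mathbf t))$. By left-invariance, the term omitting $g_-$ depends only on the letters after the opening slot of $\alpha$. The term omitting $g_+$ depends only on the letters before the closing slot of $\alpha$. Both terms are therefore orthogonal to $\chi_\alpha$. The remaining terms give
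\[
\EE[\chi_\alpha Z_{\mathbf t}]=\omega_\alpha(\mathbf t)-\delta\eta_\alpha(\mathbf t).
\]
By Bessel's inequality again, $\|\omega-\delta\eta\|_2\leq\frac12$. Proposition \ref{system} now gives $\|\eta\|_2\geq M$.
\end{proof}

\subsection{Summing over scales}\label{s.assemble}

\begin{proof}[Proof of Theorem \ref{A}]
We define cochains $b_1,b_2,\dots$ inductively. At stage $j$, apply the construction with
\[
M_j=j^2\Big(1+\sum_{i<j}\|b_i\|_\infty\Big).
\]
Write $\omega^j$, $\Psi_j$ and $b_j$ for the resulting objects. Choose the scale $L_j\geq2$ so large that Propositions \ref{upper} and \ref{lower} apply, and so that:
\begin{itemize}
\item the errors in \eqref{db} and in Proposition \ref{upper} are at most $2^{-j}$;
\item $L_j>L_i^4$ for all $i<j$;
\item $L_j$ exceeds the diameter in $X$ of every test tuple from an earlier stage.
\end{itemize}

The intervals $[L_j^{1/2},L_j^2]$ are disjoint, and the positions $\tau_i$ depend only on $x$, $x'$ and $\mathbf y$. Proposition \ref{upper} thus gives $\sum_j|\overline I_{\omega^j}(x,x';\mathbf y)|\leq E_k+1$. By \eqref{Psi} and \eqref{db},
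\begin{equation}\label{sum}
\sum_j|\delta b_j(\mathbf x)|\leq C_n\coloneqq n(n+1)(E_k+1)+1\qquad\text{for all }\mathbf x\in X^{n+1}.
\end{equation}

For $\xi\in\ell^\infty(\NN)$, let $b_\xi=\sum_j\xi_jb_j$. The sum is finite on each tuple, because $b_j$ vanishes on tuples of diameter at most $L_j$. By \eqref{sum}, $\delta b_\xi$ is bounded, and we define $\Phi(\xi)=[\delta b_\xi]\in EH^n_b(G)$. Each $b_j$ is bounded, so changing finitely many $\xi_j$ does not change $\Phi(\xi)$. Hence $\|\Phi(\xi)\|\leq C_n\limsup|\xi_j|$.

Now let $B$ be any bounded invariant cochain of degree $n-1$, and let $\epsilon=\|\delta b_\xi-\delta B\|_\infty$. Suppose that $|\xi_j|>4\epsilon$. The cochains $\delta b_i$ with $i>j$ vanish on the test tuples of stage $j$. So Proposition \ref{lower} applies at that stage to $\xi_j^{-1}(B-\sum_{i<j}\xi_ib_i)$, and gives
\[
|\xi_j|M_j\leq\|B\|_\infty+\|\xi\|_\infty\sum_{i<j}\|b_i\|_\infty.
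\]
By the choice of $M_j$, we conclude that for every $j$,
\[
|\xi_j|\leq\max\big\{4\epsilon,\ j^{-2}\max\{\|B\|_\infty,\|\xi\|_\infty\}\big\}.
\]
Thus $\limsup|\xi_j|\leq4\epsilon$. Taking the infimum over $B$ gives the lower bound for $\|\Phi(\xi)\|$. If $\Phi(\xi)=0$, we may take $\epsilon=0$, and obtain $\xi_j=O(j^{-2})$.

It follows that $\ell^\infty/c_0$ embeds in $\overline H{}^n_b(G)$. The sequences $(j^{-s})_j$ with $0<s<1$ give linearly independent classes in $N^n_b(G)$.
\end{proof}

\section{Surfaces and trees}\label{s.app}

\subsection{The fine curve graph}
Let $S$ be a closed orientable surface of positive genus. The vertices of the \emph{fine curve graph} $X$ are the smooth essential simple closed curves in $S$. Two curves are adjacent if they are disjoint or, when $S$ is the torus, if they meet in at most one point. We use the following result.

\begin{theorem}[Bowden, Hensel and Webb {\cite[\S\S3 and 5]{BHW}}]\label{fine}
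The graph $X$ is connected and Gromov hyperbolic. The action of $\Diff_0(S)$ on $X$ has two independent and inequivalent loxodromic elements.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{B}]
Let $X'$ be the graph defined in the same way with topological curves, on which $\Homeo_0(S)$ acts. We use three standard facts from surface topology.
\begin{itemize}
\item Every homeomorphism is a uniform limit of diffeomorphisms. These can be taken in $\Diff_0(S)$ if the homeomorphism is in $\Homeo_0(S)$.
\item Every edge of $X'$ is the image of an edge of $X$ under a homeomorphism.
\item Every vertex $c$ of $X'$ is disjoint from some vertex $c^*$ of $X$. All curves close enough to $c$ are then also disjoint from $c^*$.
\end{itemize}
If $c_1,c_2$ are adjacent in $X'$, the first two facts give adjacent smooth curves arbitrarily close to them. By the third, $d_X(c_1^*,c_2^*)\leq3$. It follows that $d_{X'}\leq d_X\leq3d_{X'}+2$ on smooth curves, and that the inclusion $X\to X'$ is a quasi-isometry. So $X'$ is hyperbolic, and the elements $f,f'$ from Theorem \ref{fine} are independent and loxodromic on $X'$.

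Suppose that $f\sim f'$ for the action of $G$ on $X'$. Each element $g$ in the definition of $\sim$ is applied to only finitely many curves. Replacing $g$ by a close enough element of $\Diff_0(S)$ moves each of their images by at most $2$ in $X'$. Hence $\Diff_0(S)$ moves arbitrarily long pieces of one axis uniformly close to the other, respecting orientations. This holds in $X'$, and therefore in $X$, contradicting Theorem \ref{fine}.

Thus Theorem \ref{A} applies to the action of $G$ on $X'$. The case $n=2$ follows from \cite[Theorem 1]{BF}.
\end{proof}

\subsection{Actions on trees}
In a tree, $f\sim f'$ means that every finite segment of the translation axis of $f$ can be moved by $G$ into the translation axis of $f'$, respecting orientations. A minimal action with no fixed end, on a tree which is not a point or a line, has independent loxodromic elements. All the actions below are of this kind. By Remark \ref{indep}, we only need to find an inequivalent pair.

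\begin{proof}[Proof of Theorem \ref{C}]
For (1), we use the Bass--Serre tree. For the amalgam, choose $b\in B\setminus C$, and choose $a_1,a_2\in A\setminus C$ in different double cosets of $C$. An ordered pair of edges at a vertex of type $A$ determines an element of $C\backslash A/C$, and this element is invariant under the group. Along the oriented axis of $a_ib$ it is always $Ca_iC$. Hence $a_1b\not\sim a_2b$.

For the HNN extension, the edges of the tree carry an invariant orientation. All edges on the axis of the stable letter $t$ point the same way, so $t\not\sim t^{-1}$.

For (2), suppose first that there are two inequivalent loxodromic elements. The cocycles $\delta b_\xi$ factor through the orbit map, and vertex stabilizers are open, so these cocycles are continuous. A linear relation between their classes in $H^n_{cb}(G)$ would also hold in $H^n_b(G)$. By Theorem \ref{A}, $H^n_{cb}(G)$ is infinite-dimensional for $n\geq3$.

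Suppose instead that every loxodromic element is equivalent to a given one, $f$. Pairs of endpoints of axes are dense in $\partial T\times\partial T$, so every finite oriented segment lies on an oriented axis. Let $\ell$ be an oriented line through a vertex $x$. For each $R$, some $g_R\in G$ maps the $R$-neighborhood of $x$ in $\ell$ into the axis of $f$, respecting orientations. After composing with powers of $f$, we may assume that the points $g_Rx$ lie in a finite set. Since $T$ is locally finite and $G$ is closed, a subsequence converges to an element of $G$ which maps $\ell$ to the oriented axis of $f$.

Hence $G$ is $2$-transitive on $\partial T$. As $G$ is not compact, \cite[Lemma 3.1.1]{BuMo} shows that its action on $T$ is strongly transitive. Bucher and Monod \cite{BM} proved that a locally compact group acting properly and strongly transitively on a locally finite tree has $H^n_{cb}=0$ for all $n\geq1$.
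\end{proof}

\end{document}
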